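\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, cite}
\allowdisplaybreaks

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\proof}{{\noindent\em Proof. }}
\newcommand{\proofend}{\hfill $\Box$\medskip\medskip}

\title{The Relaxation Time of Bird Flocking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document} \maketitle

\begin{abstract}
In the standard models of flocking, each of $n$ birds repeatedly averages its velocity with those of the birds within unit distance. Unless the number of flocks is bounded, the known bounds on the time it takes the velocities to settle are exponential in $n$. We show that, for symmetric weights, the true dependence is logarithmic. If the birds start in a ball of radius $R$, the worst-case time to come within $\eps$ of the limit velocities is
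$$\Theta\Bigl(\frac{R}{\eps}+\frac{\log (1+n\eps)}{\eps^{2}}\Bigr).$$
No assumption is made on connectivity, hysteresis, or initial velocities. We also prove polynomial bounds for the Motsch-Tadmor model and for the constant-speed Vicsek model with headings in a half-space, provided that the cutoff is smooth or has hysteresis. These bounds are polylogarithmic when the birds have inertia and the cutoff is sufficiently soft. As a further application, we obtain a convergence rate for all solutions of the Cucker-Smale equations beyond the critical exponent.
\end{abstract}

\vspace{1cm}

\section{Introduction}\label{sec:intro}

We study groups of birds that fly in Euclidean space and align their velocities by averaging over nearby birds. The models of Vicsek et al.~\cite{vicsek}, Cucker and Smale~\cite{CS}, and Motsch and Tadmor~\cite{MT} are all of this kind. They are hard to analyze because of feedback: the network determines the velocities, which determine the next network. The velocities are known to converge under mild conditions~\cite{HB, JLM, moreau}. Our question is how long this takes.

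Most rates in the literature assume that the network stays connected, or impose a condition that keeps it so, such as long-range interaction, strong coupling, or high density~\cite{CS, HL, MPT, MT, TG}. The first bound free of such assumptions is due to Chazelle~\cite{chazFlock}. For a model with a minute amount of hysteresis, he proved that the flight directions settle in $n^{O(n^3)}$ steps, although the last change in the network can come after a tower-of-twos number of steps. The best bound to date is by Chazelle and Karntikoon~\cite{CK}, who use the theory of the $s$-energy~\cite{chazE1, chazE2}. If the weights are fixed and at least $\rho$, new edges obey a hysteresis rule, and there are never more than $m$ flocks, they show that the velocities are within $\eps$ of their limits after
\begin{equation}\label{old}
O\Bigl(\frac{n^2}{\rho}\log\frac{1}{\eps}+ \frac{m\, n^{2m+4}}{\rho^{m+1}}\log\frac{n}{\rho}\Bigr)
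\end{equation}
steps. This is polynomial only for bounded $m$, while $m$ is decided by the dynamics and can be as large as $n$. They also show that the $s$-energy itself can be exponential in $m$.

Our main result is that the number of flocks plays no role. For symmetric weights, with a self-weight of at least $1/2$, the worst-case relaxation time is $\Theta(R/\eps+\eps^{-2}\log(1+n\eps))$, where $R$ is the initial radius of the group. The upper bound holds even if an adversary chooses, at each step, which nearby birds interact and how strongly. It extends to all reversible systems, and it replaces~(\ref{old}) by $O(n^2/\rho)\log(n/\rho\eps)$ for every $m$. Without the hysteresis rule, the same model relaxes in time $O(\eps^{-2}\log(n/\rho))$. We also show that each bird stays forever within a bounded distance of a uniform straight-line motion.

In the Vicsek and Motsch-Tadmor models, a bird divides by its current number of neighbors, so momentum is not conserved. On arbitrary graph sequences, this kind of averaging is exponentially slow even when every graph is connected~\cite{AKL, OT}, and we show that locality alone does not prevent exponential delays. We prove that both models nevertheless relax in polynomial or polylogarithmic time if the cutoff is smooth or obeys the hysteresis rule of~\cite{CK}. One case is left open: division by the number of neighbors, with a discontinuous cutoff and no hysteresis.

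Like~\cite{chazFlock, CK}, we bound the difference between a bird's velocity and its line of sight from the origin. We do so through the vector $x_i-tv_i$, familiar from dispersion estimates in kinetic theory~\cite{perthame}. Chazelle~\cite{chazFlock} introduced a ``virtual bird'' that flies back in time and hops between neighbors. We let it hop at random, so that $x_i-tv_i$ is, up to an initial position, the expected sum of its hops. The earlier proofs bound the number of hops. We show instead that they mostly cancel. For this we adapt the comparison of displacement and entropy that goes back to Nash~\cite{nash} (see also~\cite{carne, varopoulos}) and the evolving sets of~\cite{LS, MP}. Bounds of this type are known for walks among increasing conductances~\cite{DHZ} but fail for general time-dependent ones~\cite{ABGK, HK}. To handle the Vicsek and Motsch-Tadmor models, we use the feedback. Conductances change only when neighboring velocities differ, and such differences are controlled by $x_i-tv_i$ itself.

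Section~\ref{sec:prelim} defines the models and states the main theorems. Section~\ref{sec:proofs} contains the proofs of the upper and lower bounds. Section~\ref{sec:app} derives the consequences for specific models.

\section{Preliminaries and Models}\label{sec:prelim}

There are $n\geq 2$ birds in $\mathbb{R}^d$, with positions $x_i(t)$ and velocities $v_i(t)$. The norm is Euclidean, logarithms are natural, and $\|x_i(0)\|\leq R$ for all $i$. We omit $t$ when it is understood.

\paragraph{Flocking dynamics.}

A {\em flocking system} evolves by
\begin{equation}\label{model}
x(t+1)= x(t)+v(t+1), \qquad v(t+1)=P_t\, v(t).
\end{equation}
Here $P_t=(p_{ij})=\text{diag}(q(t))^{-1}M_t$, where $M_t=(m_{ij})$ is a symmetric nonnegative matrix with positive row sums $q_i(t)$, called the {\em masses}. A pair with $m_{ij}>0$ is an {\em edge}. We require {\em locality}: $\|x_i(t)-x_j(t)\|\leq 1$ for every edge at time $t$. Otherwise $M_t$ may depend on the history in any way. We consider three models.

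\begin{itemize}
\item
{\sc rev}: \ a {\em reversible} system is one whose masses do not depend on $t$. We write $\pi=q/\|q\|_1$ and $N=1/\min_i\pi_i$, so $N=n$ if the matrices $P_t$ are symmetric. The system has {\em gap} $\sigma>0$ if every eigenvalue of every $P_t$ is at least $\sigma-1$. This condition only excludes oscillation and has nothing to do with connectivity. If all diagonal entries are at least $\rho$, we may take $\sigma=2\rho$.

\item
{\sc mt}: \ a {\em Motsch-Tadmor} system is given by affinities $\psi_{ij}(t)=\psi_{ji}(t)\in[0,1]$ that vanish beyond distance 1, with $\psi_{ii}=1$. For a constant $\lambda\in(0,1]$, the velocity $v_i(t+1)$ is
$$
\bar v_i=(1-\lambda)v_i+\frac{\lambda}{d_i}\sum_j\psi_{ij}v_j, \qquad \text{where } d_i=\sum_j\psi_{ij}.
$$
The self-weight is at least $1-\lambda+\lambda/n$. The birds have {\em inertia} if $\lambda<1$.

\item
{\sc vic}: \ a {\em Vicsek} system is the nonlinear variant in which all birds have the same speed $v_o$ and $v_i(t+1)=v_o\,\bar v_i/\|\bar v_i\|$. The original rule has $\lambda=1$. We assume that the first coordinate of each $v_i(0)$ is at least a constant $c_o>0$. (Some such assumption is needed to keep $\bar v_i$ from vanishing.)
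\end{itemize}

\noindent
An {\sc mt} or {\sc vic} system is {\em $\Lambda$-soft} if, for all $i$ and $t\geq 1$,
\begin{equation}\label{soft}
\sum_j\bigl(\psi_{ij}(t)-\psi_{ij}(t-1)\bigr)_+
\leq \Lambda\Bigl(d_i(t)\sum_j\psi_{ij}(t)\,\|v_i(t)-v_j(t)\|^2\Bigr)^{1/2}.
\end{equation}
In words, affinities grow only through relative motion. We verify this condition for smooth cutoffs and for hysteresis in~\S\ref{app:vic}.

\paragraph{Relaxation times.}

Write $v_i^\infty=\lim_{t\to\infty} v_i(t)$. The {\em relaxation time} $T_\eps$ is the least $T$ such that $\|v_i(t)-v_i^\infty\|\leq\eps$ for all $i$ and all $t\geq T$. The upper bounds below include the claim that the limits exist.

\begin{theorem}\label{thm:rev}
\hfill
\begin{enumerate}
\item[\rm (a)] In any {\sc rev} system with gap $\sigma$, for $0<\eps\leq 1$,
$$T_\eps\leq \Bigl\lceil\, \frac{8R}{\eps}+\frac{128\log(1+N\eps)}{\sigma\eps^2}\,\Bigr\rceil.$$
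\item[\rm (b)] In any such system, $\|x_i(t)-t\,v_i^\infty\|\leq R+16N/\sigma$ for all $i$ and $t$.
\item[\rm (c)] For all $n\geq 2$, $R\geq 0$, and $0<\eps\leq 1/128$, there is a system on the line, with symmetric matrices $P_t$ whose diagonal entries are at least $1/2$, such that
$T_\eps\geq c\,\bigl(R/\eps+\eps^{-2}\log(1+n\eps)\bigr)$, for an absolute constant $c>0$.
\end{enumerate}
\end{theorem}

The systems in (c) have $N=n$ and $\sigma=1$, so (a) is optimal in $n$, $R$, and $\eps$ simultaneously. This refers to the worst case over all local rules; a particular rule may be faster. By (b), the group always splits into clusters of bounded diameter with distinct limit velocities.

\begin{theorem}\label{thm:vic}
In any $\Lambda$-soft {\sc mt} or {\sc vic} system, for all $i$ and $t\geq 1$,
$$
\|v_i(t)-v_i^\infty\|\leq C\Bigl(\frac{R}{t}+\frac{B}{\sqrt t}\Bigr),
\qquad\text{where } B=\frac{(\Lambda+1/\rho)\log n}{\rho^{3/2}},\quad \rho=1-\lambda+\frac{\lambda}{n},
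$$
and $C$ depends only on $\lambda$, $v_o$, and $c_o$. Hence $T_\eps=O(R/\eps+B^2/\eps^2)$ for $0<\eps\leq 1$.
\end{theorem}

Some restriction on the way the masses change is necessary.

\begin{theorem}\label{thm:exp}
For all large even $n$, there is a flocking system on the line, with $R=0$, masses in $\{1,9\}$, and all diagonal entries of all $P_t$ at least $1/10$, such that $T_\eps=2^{\Omega(n)}$ for $\eps=1/(25n)$.
\end{theorem}

\paragraph{The backward walk.}

Fix an orbit, so that the matrices $P_t$ form a given sequence, and fix times $a<b$. The {\em backward walk} $X_b,X_{b-1},\ldots,X_a$ starts from some distribution $\mu_b$ on the birds and moves from $X_{t+1}=i$ to $X_t=j$ with probability $p_{ij}(t)$. The law of $X_t$ is $\mu_t=\mu_{t+1}P_t$. Given scalars or vectors $\omega_{ij}(t)$, we define the {\em current}
$$
J(\omega)=\sum_{t=a}^{b-1}\E\omega_{X_{t+1}X_t}(t)=\sum_{t=a}^{b-1}\sum_{i,j}\mu_{t+1}(i)\,p_{ij}(t)\,\omega_{ij}(t).
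$$
We call $\omega$ {\em antisymmetric} if $\omega_{ij}=-\omega_{ji}$.

The {\em intercept} of bird $i$ is $z_i(t)=x_i(t)-t\,v_i(t)$. It is the point from which the bird would have started had it always flown at its current velocity. Put $\xi_{ij}=x_i-x_j$. By~(\ref{model}),
\begin{equation}\label{zstep}
z_i(t+1)=x_i(t)-t\,v_i(t+1)=\sum_j p_{ij}(t)\bigl(z_j(t)+\xi_{ij}(t)\bigr).
\end{equation}
Therefore, with $a=0$,
\begin{equation}\label{zJ}
\sum_i\mu_b(i)\,z_i(b)=\sum_i\mu_0(i)\,x_i(0)+J(\xi).
\end{equation}

\section{Relaxation Bounds for Flocking Systems}\label{sec:proofs}

We first reduce relaxation to a bound on the intercepts, and we bound the current in one step by a loss of entropy. The three theorems are then proved in turn.

\subsection{Intercepts and entropy}

\begin{lemma}\label{lem:conv}
If $\|z_i(t)\|\leq Z_0+Z_1\sqrt t$ for all $t$, then $v_i^\infty$ exists and, for $t\geq 1$,
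$$
\|x_i(t)-t\,v_i^\infty\|\leq Z_0+3Z_1\sqrt t
\qquad\text{and}\qquad
\|v_i(t)-v_i^\infty\|\leq \frac{2Z_0}{t}+\frac{4Z_1}{\sqrt t}.
$$
\end{lemma}
\proof
By the first equality in~(\ref{zstep}),
$$\frac{x_i(s)}{s}-\frac{x_i(s+1)}{s+1}=\frac{z_i(s+1)}{s(s+1)}.$$
Summed over $s\geq t$, the norms on the right are at most $Z_0/t+Z_1\sum_{s\geq t}s^{-3/2}\leq Z_0/t+3Z_1/\sqrt t$. So $x_i(t)/t$ converges and lies within this distance of its limit. Finally, $v_i(t)=x_i(t)/t-z_i(t)/t$.
\proofend

For the rest of this subsection, $M$ is a symmetric nonnegative matrix with positive row sums $q_i$, and the eigenvalues of $P=\text{diag}(q)^{-1}M$ are at least $\sigma-1$. The matrix $P$ is self-adjoint for $\langle f,g\rangle_q=\sum_i q_if_ig_i$. Since $1-\theta^2\geq\sigma(1-\theta)$ for $\theta\in[\sigma-1,1]$, every $h\in\mathbb{R}^n$ satisfies
\begin{equation}\label{gap}
\|h\|_q^2-\|Ph\|_q^2\geq\sigma\langle h,(I-P)h\rangle_q=\frac{\sigma}{2}\sum_{i,j}m_{ij}(h_i-h_j)^2.
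\end{equation}

\begin{lemma}\label{lem:step}
Let $f\geq 0$, $g=Pf$, and $D=\sum_i q_i(f_i\log f_i-g_i\log g_i)$. Then $D\geq 0$ and, for any antisymmetric $\omega$,
$$
\Bigl\|\sum_{i,j}m_{ij}f_i\,\omega_{ij}\Bigr\|^2\leq\frac{2D}{\sigma}\sum_{i,j}m_{ij}f_i\,\|\omega_{ij}\|^2.
$$
\end{lemma}
\proof
Put $h_i=\sqrt{f_i}$. We begin with a lower bound on $D$ of a standard type (cf.~\cite{miclo}). We have $\sum_i m_{ij}f_i=q_jg_j$ and $x\log(x/y)-x+y\geq(\sqrt x-\sqrt y)^2$; hence
$$
D=\sum_{i,j}m_{ij}\Bigl(f_i\log\frac{f_i}{g_j}-f_i+g_j\Bigr)
\geq\sum_j q_j\sum_i p_{ji}\bigl(h_i-\sqrt{g_j}\,\bigr)^2
\geq\|h\|_q^2-\|Ph\|_q^2.
$$
The last step bounds each inner sum from below by the variance $(Pf)_j-(Ph)_j^2$. By~(\ref{gap}), $\sum m_{ij}(h_i-h_j)^2\leq 2D/\sigma$. By antisymmetry,
$$\sum_{i,j}m_{ij}f_i\,\omega_{ij}=\frac12\sum_{i,j}m_{ij}(h_i-h_j)(h_i+h_j)\,\omega_{ij}.$$
The lemma follows from Cauchy-Schwarz, since $\sum m_{ij}(h_i+h_j)^2\|\omega_{ij}\|^2\leq 4\sum m_{ij}f_i\|\omega_{ij}\|^2$.
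\proofend

\subsection{Reversible systems: Theorem~\ref{thm:rev}}

We scale the matrices $M_t$ so that $q=\pi$.

\begin{lemma}\label{lem:nash}
Start the backward walk at time $b$ from $\pi$ conditioned on a nonempty set $S$, and let $a=0$. If $\omega$ is antisymmetric and $\sum_j p_{ij}\|\omega_{ij}\|^2\leq\ell^2$ for all $i$ and $t$, then
$$\|J(\omega)\|\leq\ell\,\sqrt{\frac{2b}{\sigma}\log\frac{1}{\pi(S)}}\, .$$
\end{lemma}
\proof
By reversibility, the densities $f_t=\mu_t/\pi$ satisfy $f_t=P_tf_{t+1}$. Let $D_t$ be the quantity $D$ of Lemma~\ref{lem:step} for $P_t$ and $f_{t+1}$. The $t$-th term of $J(\omega)$ has norm at most $\ell\sqrt{2D_t/\sigma}$. The entropy $\sum_i\pi_if_t(i)\log f_t(i)$ equals $\log(1/\pi(S))$ at $t=b$ and is never negative, so $\sum_tD_t\leq\log(1/\pi(S))$. We conclude by Cauchy-Schwarz.
\proofend

By locality, the lemma applies to $\xi$ with $\ell=1$. It follows from~(\ref{zJ}) that, for all $t$,
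\begin{equation}\label{sets}
\Bigl\|\frac{1}{\pi(S)}\sum_{i\in S}\pi_iz_i(t)\Bigr\|\leq R+\sqrt{\frac{2t}{\sigma}\log\frac{1}{\pi(S)}}\, .
\end{equation}
Taking a single bird for $S$ already gives $T_\eps=O(R/\eps+\log N/\sigma\eps^2)$. To reach the optimal bound, we apply~(\ref{sets}) only to sets of mass at least $p$. For smaller sets, we use the fact that mass comes in units of at least $1/N$.

\begin{lemma}\label{lem:evolve}
For any $p\in[1/(2N),1]$ and all $i$ and $T$,
$$\|z_i(T)\|\leq R+\sqrt{\frac{2T}{\sigma}\log\frac1p}+\frac{16Np}{\sigma}.$$
\end{lemma}
\proof
Fix a unit vector $u$ and, for $t\leq T$, write
$$
\zeta_t(S)=\sum_{i\in S}\pi_i\Bigl(u\cdot z_i(t)-R-\sqrt{(2T/\sigma)\log(1/p)}\,\Bigr).
$$
Let $K=4N/\sigma$. Define the concave function $F$ by $F(y)=K(4py-y^2)$ for $0\leq y\leq 2p$ and $F(y)=4Kp^2$ for $y\geq 2p$. We claim that
\begin{equation}\label{claimF}
\zeta_t(S)\leq F(\pi(S))\qquad\text{for all $S$ and $t\leq T$.}
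\end{equation}
Since $F(y)\leq 4Kpy$, the case $S=\{i\}$ proves the lemma.

The claim is clear for $t=0$. Assume it at time $t<T$ and fix $S$. By~(\ref{sets}), $\zeta_{t+1}(S)\leq 0$ if $\pi(S)\geq p$, so we may assume that $y_0:=\pi(S)<p$. Let $h=P_t\mathbf{1}_S$, and let $\varphi=\sum_{i\in S,\,j\notin S}m_{ij}$ be the flow out of $S$. Following~\cite{MP}, pick $U$ uniformly in $(0,1]$ and put $S_U=\{j: h_j\geq U\}$ and $Y=\pi(S_U)$. Then $\Pr[j\in S_U]=h_j$ and $\E Y=y_0$.

Multiply~(\ref{zstep}) by $\pi_i$ and sum over $i\in S$. The coefficient of $z_j$ is $\pi_jh_j$, and the terms $m_{ij}\xi_{ij}$ with $i,j\in S$ cancel in pairs. By locality and the induction hypothesis,
$$
\zeta_{t+1}(S)\leq\E\zeta_t(S_U)+\varphi\leq\E F(Y)+\varphi=F(y_0)-\E g(Y)+\varphi,
$$
where $g(y)=F(y_0)+F'(y_0)(y-y_0)-F(y)$. It remains to show that $\E g(Y)\geq\varphi$.

The function $g$ is convex and equals $K(y-y_0)^2$ on $[0,2p]$. Since $2p-y_0>p$, it follows that $g(y)\geq K|y-y_0|\min\{|y-y_0|,p\}$ for all $y\geq 0$. Let $Y'$ be an independent copy of $Y$. The sets $S_U$ are nested, so $|Y-Y'|$ is either $0$ or at least $1/N$. One of $Y,Y'$ is at distance at least $|Y-Y'|/2$ from $y_0$; therefore
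$$g(Y)+g(Y')\geq\frac{K}{4N}\,|Y-Y'|=\frac{|Y-Y'|}{\sigma}.$$
By nestedness again and~(\ref{gap}),
$$
\E|Y-Y'|=2\sum_j\pi_jh_j(1-h_j)=2\bigl(\|\mathbf{1}_S\|_\pi^2-\|P_t\mathbf{1}_S\|_\pi^2\bigr)\geq 2\sigma\varphi.
$$
Thus $\E g(Y)\geq\varphi$, which proves~(\ref{claimF}).
\proofend

Part (b) of Theorem~\ref{thm:rev} follows from Lemmas~\ref{lem:conv} and~\ref{lem:evolve} with $p=1$. For part (a), take $p=1/(1+N\eps)$ and write $L=\log(1+N\eps)$. Since $y/(1+y)\leq\log(1+y)$, we have $Np\leq L/\eps$. The two lemmas give
$$
\|v_i(t)-v_i^\infty\|\leq\frac{2R}{t}+\frac{32L}{\sigma\eps t}+4\sqrt{\frac{2L}{\sigma t}}\, .
$$
For $t\geq 8R/\eps+128L/\sigma\eps^2$, this is at most $\eps/4+\eps/4+\eps/2$.
\proofend

\paragraph{A lower bound for reversible systems.}

We prove part (c). It suffices to match each of the two terms separately. Birds that are not mentioned never interact. For the first term, start two birds at $-R$ and $R$ with velocities $2\eps$ and $-2\eps$. At time $\lfloor R/2\eps\rfloor$ they are within distance $4\eps$, and we let them average their velocities. Then $T_\eps\geq R/2\eps$.

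For the second term, we arrange the birds in layers of growing size, so that the backward walk has a drift. Let $w=\lfloor 1/(64\eps)\rfloor\geq 2$ and $\gamma=1/(8w)\geq 8\eps$. Layer $k$ has $n_k=2^{\lfloor k/w\rfloor}$ birds, and $s_k:=n_0+\cdots+n_k\leq 2wn_k$. We use layers $0,\ldots,K$, where $K\geq 1$ is the largest index with $s_K\leq n$. From $n<s_{K+1}\leq\sum_{k=0}^{K+1}e^{k/w}\leq w(e^{(K+2)/w}-1)$, we obtain
\begin{equation}\label{Kbig}
3K\geq K+2\geq w\log(1+n/w)\geq\frac{\log(1+n\eps)}{128\,\eps}.
\end{equation}
Let $P$ be the symmetric stochastic matrix with entry $\gamma s_k/(n_kn_{k+1})$ between each bird of layer $k$ and each bird of layer $k+1$, and no other off-diagonal entries. It induces a chain on the layers, reversible with respect to $\bar\pi_k=n_k/s_K$. The chain moves up from $k<K$ with probability $u_k=\gamma s_k/n_k\leq 1/4$ and down from $k>0$ with probability $l_k=\gamma s_{k-1}/n_k\leq 1/4$; we set $u_K=l_0=0$. So the diagonal of $P$ is at least $1/2$. The drift $u_k-l_k$ equals $\gamma$ for $k<K$ and $\gamma(1-1/\bar\pi_K)$ for $k=K$.

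The transition operator maps a function on the layers with increments $\Delta_k$ ($0\leq k<K$) to one with increments
$$u_{k+1}\Delta_{k+1}+(1-u_k-l_{k+1})\Delta_k+l_k\Delta_{k-1}.$$
The coefficients are nonnegative, and their sum is at most 1 because the drift is nonincreasing. So the operator preserves monotonicity and does not increase $\max_k|\Delta_k|$.

Let $Y_t$ be the chain started at $0$. We claim that $\E Y_t\geq\min\{\gamma t/2,K/4\}$. By reversibility, the density $f_s(k)=\Pr[Y_s=k]/\bar\pi_k$ evolves by the same operator. It is therefore nonincreasing in $k$, and its minimum $f_s(K)$ is nondecreasing in $s$. If $f_t(K)\leq 1/2$, then $\E Y_{s+1}-\E Y_s=\gamma(1-f_s(K))\geq\gamma/2$ for all $s<t$. Otherwise $\E Y_t\geq\frac12\sum_kk\bar\pi_k\geq K/4$, since $\bar\pi_k$ is nondecreasing. This proves the claim.

Put $T=\lfloor K/(16\eps)\rfloor$. Start all birds at the origin, with velocity $k/2T$ in layer $k$. Let $P_t=P$ for $T\leq t<2T$ and $P_t=I$ otherwise. The velocities of consecutive layers never differ by more than $1/2T$, so these layers stay within distance 1 until time $2T$, and locality holds. Layer $0$ has velocity $0$ at time $T$, while its limit velocity is
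$$\frac{\E Y_T}{2T}\geq\min\Bigl\{\frac{\gamma}{4},\frac{K}{8T}\Bigr\}\geq 2\eps.$$
Hence $T_\eps>T\geq K/(32\eps)$, and part (c) follows from~(\ref{Kbig}).
\proofend

\subsection{Vicsek and Motsch-Tadmor systems: Theorem~\ref{thm:vic}}

When the masses vary, the entropy of the backward walk can increase, and Lemma~\ref{lem:nash} fails. We show that it increases by only $O(\log n)$ each time the walk uses a weight that was absent one step earlier. Softness bounds the number of such steps by the velocity differences met along the walk. These differences are in turn bounded by the intercepts. Together, the three estimates give a recurrence for the largest intercept.

For $a<t<b$, define
$$
\alpha_t=\sum_{i,j}\mu_{t+1}(i)\,\frac{\bigl(m_{ij}(t)-m_{ij}(t-1)\bigr)_+}{q_i(t)}
\qquad\text{and}\qquad A=\sum_{a<t<b}\alpha_t .
$$
The next lemma concerns only the matrices and makes no use of geometry.

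\begin{lemma}\label{lem:vary}
Suppose that $q_i(t)\geq 1$, $\sum_iq_i(t)\leq Q$, and $p_{ii}(t)\geq\rho$ for all $i$ and $t$. Let $L=\log(1+Q/\rho)$. If $\omega$ is antisymmetric and $\|\omega_{ij}\|\leq 1$ on all edges, then, for any $\mu_b$,
$$\|J(\omega)\|\leq 3\sqrt{(b-a)(1+A)L/\rho}\, .$$
\end{lemma}
\proof
The matrix $M_{a-1}$ plays no role in the statement, so we redefine it as $M_a$ and set $\alpha_a=0$. Let $\Phi(x)=\int_0^x\log(1+Qs)\,ds$. This function is convex and nonnegative, $\Phi(0)=0$, and $\Phi'\leq L$ on $[0,1/\rho]$. It differs from $(x+1/Q)\log(x+1/Q)$ by an affine function. For $a-1\leq t<b$, put
$$H_t=\sum_iq_i(t)\,\Phi\Bigl(\frac{\mu_{t+1}(i)}{q_i(t)}\Bigr)\in[0,L].$$

Fix $t\in[a,b)$ and let $f_i=\mu_{t+1}(i)/q_i(t)$. Let $\tilde M$ be the entrywise minimum of $M_t$ and $M_{t-1}$, with row sums $\tilde q$ and transition matrix $\tilde P$. We have $\tilde q_i\leq\min\{q_i(t),q_i(t-1)\}$ and $\tilde m_{ii}\geq\rho\min\{q_i(t),q_i(t-1)\}$. Hence $\tilde q_i\geq\rho$, and $\tilde P$ has gap $2\rho$. Moreover,
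$$\mu_t(j)=\sum_im_{ij}f_i=\tilde q_j(\tilde Pf)_j+\beta_j,\qquad\text{where $\beta_j\geq 0$ and $\textstyle\sum_j\beta_j=\alpha_t$.}$$
Let $D_t=\sum_j\tilde q_j\bigl(\Phi(f_j)-\Phi((\tilde Pf)_j)\bigr)$. This is the quantity $D$ of Lemma~\ref{lem:step} for $\tilde M$ and the function $f+1/Q$. Since $q\,\Phi(\mu/q)$ is nonincreasing in $q$ and $\mu_t(j)/\tilde q_j\leq 1/\rho$,
$$
H_{t-1}\leq\sum_j\tilde q_j\,\Phi\Bigl(\frac{\mu_t(j)}{\tilde q_j}\Bigr)
\leq\sum_j\tilde q_j\,\Phi\bigl((\tilde Pf)_j\bigr)+L\alpha_t
\leq H_t-D_t+L\alpha_t .
$$
Therefore $\sum_tD_t\leq(1+A)L$.

By antisymmetry, $\sum\tilde m_{ij}\omega_{ij}=0$, so the $t$-th term of $J(\omega)$ equals
$$\sum_{i,j}\tilde m_{ij}\Bigl(f_i+\frac1Q\Bigr)\omega_{ij}+\sum_{i,j}(m_{ij}-\tilde m_{ij})f_i\,\omega_{ij}.$$
Since $\sum_i\tilde q_i(f_i+1/Q)\leq 2$, Lemma~\ref{lem:step} bounds its norm by $\sqrt{2D_t/\rho}+\alpha_t$. Summing over $t$ gives $\|J(\omega)\|\leq\sqrt{2(b-a)(1+A)L/\rho}+A$. The lemma follows from $A\leq\sqrt{(b-a)A}$ and $L/\rho\geq 1$.
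\proofend

From now on $\rho=1-\lambda+\lambda/n$. The letters $C$ and $c$ denote positive constants that depend only on $\lambda,v_o,c_o$ and may change from line to line.

\bigskip\noindent
{\em A common form.}\ \ \
In the {\sc vic} case, split off the first coordinate and write $x_i=(\tau_i,y_i)$ and $v_i=c_i\,(1,w_i)$, so that $c_i=v_o/\sqrt{1+\|w_i\|^2}$. In the {\sc mt} case, put $\tau_i=t$, $y_i=x_i$, $w_i=v_i$, and $c_i=c_o=1$. Let $k_{ij}=\lambda\psi_{ij}$ for $i\neq j$ and $k_{ii}=\lambda+(1-\lambda)d_i$, so that $\bar v_i=\sum_jk_{ij}v_j/d_i$. Define $M_t$ and $P_t$ by $m_{ij}=c_ik_{ij}c_j/c_o^2$. In both cases,
$$
w(t+1)=P_t\,w(t),\qquad
(\tau_i,y_i)(t+1)=(\tau_i,y_i)(t)+c_i(t+1)\bigl(1,w_i(t+1)\bigr).
$$
In particular $\max_i\|w_i\|$ never increases, so in the {\sc vic} case $c_o\leq c_i\leq v_o$ and $\|w_i\|\leq C$ at all times. In both cases, $v_i$ and $c_i$ are $C$-Lipschitz functions of $w_i$, and
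\begin{equation}\label{compare}
1\leq q_i\leq Cn,\qquad c\,k_{ij}/d_i\leq p_{ij}\leq C\,k_{ij}/d_i,\qquad p_{ii}\geq c\rho .
\end{equation}
So Lemma~\ref{lem:vary} applies with $c\rho$ in place of $\rho$, and $L\leq C\log n$.

We extend the earlier notation by setting $z_i=y_i-\tau_iw_i$ and $\xi_{ij}=y_i-y_j-(\tau_i-\tau_j)w_j$. As in~(\ref{zstep}),
\begin{equation}\label{zstep2}
z_i(t+1)=y_i(t)-\tau_i(t)w_i(t+1)=\sum_jp_{ij}(z_j+\xi_{ij}),
\qquad z_j+\xi_{ij}=z_i+\tau_i(w_i-w_j).
\end{equation}
Since $\xi_{ij}+\xi_{ji}=(\tau_i-\tau_j)(w_i-w_j)$, locality shows that, on every edge,
\begin{equation}\label{xi}
\|\xi_{ij}\|\leq C\qquad\text{and}\qquad\|\xi_{ij}+\xi_{ji}\|\leq\|w_i-w_j\| .
\end{equation}
Let $Z(t)$ be the maximum of $\|z_i(s)\|$ over all $i$ and $s\leq t$. Put $t_1=1$ for {\sc mt} and $t_1=1+\lceil 2R/c_o\rceil$ for {\sc vic}. Then
\begin{equation}\label{start}
Z(t_1)\leq C(R+1)\qquad\text{and}\qquad\tau_i(t)\geq c_ot/2\ \text{ for }t\geq t_1 .
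\end{equation}

Fix $a\geq t_1$ and $b\in(a,2a]$, and start the backward walk at time $b$ from any one bird. Write $\Lambda'=\Lambda+1/\rho$ and
$$
\phi_i(t)=\Bigl(\sum_jp_{ij}\|w_i-w_j\|^2\Bigr)^{1/2},\qquad
s_t=\sum_i\mu_{t+1}(i)\,\phi_i(t),\qquad
\Sigma=\sum_{t=a}^{b-1}s_t .
$$
Finally, let $G=\sqrt{(a/\rho)(1+\Lambda'\Sigma)\log n}$.

\begin{lemma}\label{lem:current}
If $\|\omega_{ij}\|\leq\ell$ and $\|\omega_{ij}+\omega_{ji}\|\leq\ell\,\|w_i-w_j\|$ on every edge for $a\leq t<b$, then $\|J(\omega)\|\leq C\ell G$.
\end{lemma}
\proof
We first show that $A\leq C\Lambda'\Sigma$. For $x,y,z\geq 0$, we have $(1-xyz)_+\leq(1-x)_++(1-y)_++(1-z)_+$. Hence, summing over the edges at time $t$,
$$
\alpha_t\leq\sum_{i,j}\mu_{t+1}(i)\,p_{ij}(t)
\Bigl[\Bigl(1-\frac{k_{ij}(t-1)}{k_{ij}(t)}\Bigr)_+
+\Bigl(1-\frac{c_i(t-1)}{c_i(t)}\Bigr)_+
+\Bigl(1-\frac{c_j(t-1)}{c_j(t)}\Bigr)_+\Bigr].
$$
The sum $\sum_j(k_{ij}(t)-k_{ij}(t-1))_+$ is at most the left-hand side of~(\ref{soft}). By~(\ref{compare}) and softness, the first term in the bracket therefore contributes at most $C\Lambda s_t$. Next,
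$$\bigl(1-c_i(t-1)/c_i(t)\bigr)_+\leq C\|w_i(t)-w_i(t-1)\|\leq C\phi_i(t-1).$$
So the third term contributes at most $C\sum_j\mu_t(j)\phi_j(t-1)=Cs_{t-1}$. The second contributes at most $Cs_{t-1}/\rho$, because $\mu_t(i)\geq p_{ii}\,\mu_{t+1}(i)$. Summing over $a<t<b$ gives $A\leq C\Lambda'\Sigma$.

By Lemma~\ref{lem:vary}, the current of the antisymmetric part of $\omega$ is at most $C\ell G$. The symmetric part has norm at most $\ell\min\{1,\|w_i-w_j\|\}\leq\ell\,\|w_i-w_j\|^{1/2}$. Its current is at most $\ell\sum_t\sqrt{s_t}\leq\ell\sqrt{a\Sigma}\leq C\ell G$.
\proofend

\begin{lemma}\label{lem:sigma}
$\Sigma\leq C\,(Z(2a)+G)/\sqrt{\rho a}$.
\end{lemma}
\proof
The variance of $w_j$, for $j$ drawn from the $i$-th row of $P_t$, is $\frac12\sum_{j,k}p_{ij}p_{ik}\|w_j-w_k\|^2\geq p_{ii}\phi_i^2$. By~(\ref{zstep2}), it follows that
$$\|z_i(t+1)\|^2\leq\sum_jp_{ij}\|z_j+\xi_{ij}\|^2-c\rho\,\tau_i^2\phi_i^2 .$$
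Put $\omega_{ij}=\xi_{ij}\cdot(z_i+z_j)$. The last identity in~(\ref{zstep2}) gives
$$\|z_j+\xi_{ij}\|^2=\|z_j\|^2+\omega_{ij}+\tau_i\,\xi_{ij}\cdot(w_i-w_j).$$
Averaged over $j$, the last term is at most $C\tau_i\phi_i\leq\frac c2\rho\,\tau_i^2\phi_i^2+C/\rho$. By~(\ref{start}), for $a\leq t<b$,
$$
c\rho a^2\phi_i^2\leq\sum_jp_{ij}\bigl(\|z_j\|^2+\omega_{ij}\bigr)-\|z_i(t+1)\|^2+C/\rho .
$$
Average this with the weights $\mu_{t+1}(i)$ and sum over $t$. The squared intercepts telescope. By~(\ref{xi}), Lemma~\ref{lem:current} applies to $\omega$ with $\ell=CZ$, where $Z=Z(2a)$. Since $a/\rho\leq CG^2$, we find that
$$
\rho a^2\sum_ts_t^2\leq C\bigl(Z^2+ZG+a/\rho\bigr)\leq C(Z+G)^2 .
$$
The lemma follows from $\Sigma^2\leq a\sum_ts_t^2$.
\proofend

\noindent
{\em The recurrence.}\ \ \
Put $\Gamma=B\sqrt a$. Substituting Lemma~\ref{lem:sigma} into the definition of $G$ gives $G^2\leq C\Gamma^2+C\Gamma(Z(2a)+G)$; hence $G\leq C\Gamma+C\sqrt{\Gamma Z(2a)}$. By~(\ref{zstep2}), (\ref{xi}), and Lemma~\ref{lem:current}, the intercept of the starting bird at time $b$ has norm at most $Z(a)+\|J(\xi)\|\leq Z(a)+CG$. The bird and the time $b\in(a,2a]$ were arbitrary, so
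$$Z(2a)\leq Z(a)+C\Gamma+C\sqrt{\Gamma Z(2a)}\, .$$
Solving this quadratic inequality yields
$$\sqrt{Z(2a)}\leq\sqrt{Z(a)}+C\sqrt B\,a^{1/4}.$$
We sum over $a=t_1,2t_1,4t_1,\ldots$ and use~(\ref{start}) to obtain $Z(t)\leq C(R+B\sqrt t)$ for all $t\geq 1$.

We finish as in Lemma~\ref{lem:conv}. For $t\geq t_1$, by~(\ref{zstep2}),
$$
\frac{y_i(t)}{\tau_i(t)}-\frac{y_i(t+1)}{\tau_i(t+1)}=z_i(t+1)\Bigl(\frac{1}{\tau_i(t)}-\frac{1}{\tau_i(t+1)}\Bigr),
$$
which has norm at most $CZ(t+1)/t^2$. So $y_i/\tau_i$ converges, and $w_i=(y_i-z_i)/\tau_i$ is within $C(R/t+B/\sqrt t)$ of the same limit. This proves Theorem~\ref{thm:vic} for $t\geq t_1$, since $v_i$ is a Lipschitz function of $w_i$. The range $1\leq t<t_1$ occurs only for {\sc vic}. There the bound is trivial, because $(R+1)/t\geq c$ and all speeds equal $v_o$.
\proofend

\subsection{Unrestricted masses: Theorem~\ref{thm:exp}}

We steer the backward walk with moving weights, in the spirit of the examples in~\cite{ABGK, AKL}. The additional difficulty is to keep the birds within range of one another for exponentially long. We do so by reversing all velocities, almost without loss, every $n$ steps.

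Label the birds by $\mathbb{Z}_n$, viewed inside the circle $\mathbb{R}/n\mathbb{Z}$. The two {\em centers} at time $t$ are the points $t/2$ and $t/2+n/2$ of this circle. At time $t$, match the birds in pairs $\{i,i+1\}$ with $i\equiv t \pmod 2$, and call $i$ the label of the pair. Its {\em leader} is $i+1$ if a shortest arc from $i$ to the set of centers runs in the positive direction, and $i$ otherwise. Both birds of the pair give weight $9/10$ to the leader and $1/10$ to the other. This defines $P_t$, with masses $9$ and $1$, and $P_{t+n}=P_t$.

Let $Y_t$ be the label of the pair at time $t$ that contains $X_{t+1}$ and $X_t$, and let $\delta_t\leq n/4$ be its distance to the nearest center at time $t$. We have $Y_{t-1}=Y_t\pm1$, so $\delta_{t-1}\leq\delta_t+3/2$. If $\delta_t\geq 1$, then $\delta_{t-1}\leq\delta_t-1/2$ with probability at least $9/10$. Hence
$$\E[\,2^{\delta_{t-1}}\,|\,Y_t\,]\leq 0.92\cdot 2^{\delta_t}+6 .$$
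It follows that $\E 2^{\delta_t}\leq 77$, and so $\Pr[\delta_t\geq n/8]\leq 77\cdot 2^{-n/8}$, once the walk has taken $3n$ steps. If it starts at distance at most 1 from a center, this holds at all times. As long as $\delta_t<n/8$, the walk follows one and the same center.

Let $u_i(0)=1$ if $i$ is at distance less than $n/4$ from $0$, let $u_i(0)=-1$ otherwise, and put $u(t+1)=P_tu(t)$. Start the walk at bird $i$ at time $5n$. Then $u_i(5n)=\E u_{X_0}(0)$ and, by periodicity, $u_i(4n)=\E u_{X_n}(0)$. Between times $0$ and $n$ the two centers trade places, so $u_{X_0}(0)=-u_{X_n}(0)$ except with probability at most $77(n+1)2^{-n/8}$. For large $n$, this gives $\|u(5n)+u(4n)\|_\infty\leq\eta:=2^{-n/9}$. The matrices are stochastic and periodic, so
\begin{equation}\label{flip}
\|u(t+n)+u(t)\|_\infty\leq\eta\qquad\text{for all }t\geq 4n .
\end{equation}
Starting the walk at bird $0$ at time $4n$ shows in the same way that $u_0(4n)\geq 1/2$.

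Now start all birds at the origin with velocities $u(4n)/6n$. Apply $P_t$ for $t\leq 1/4\eta$ and the identity afterward. Until then $v(t)=u(4n+t)/6n$. By~(\ref{flip}), $|x_i(t)|\leq(2n+t\eta)/6n\leq 1/2$, so locality holds. Also by~(\ref{flip}), $(-1)^jv_0(jn)\geq 1/(24n)$ whenever $jn\leq 1/4\eta$. Hence $T_\eps\geq 1/4\eta-2n$ for $\eps=1/(25n)$.
\proofend

\section{Applications}\label{sec:app}

We apply these bounds to three families of models.

\begin{itemize}
\item In~\S\ref{app:vcs}, we remove the dependence on the number of flocks from the flocking theorem of~\cite{CK}, and we treat the same model without hysteresis.
\item In~\S\ref{app:vic}, we verify softness for the Vicsek and Motsch-Tadmor models.
\item In~\S\ref{app:cs}, we drop locality and treat the Cucker-Smale equations in the regime where the birds need not form a single flock.
\end{itemize}

\subsection{The Vicsek-Cucker-Smale Model}\label{app:vcs}

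In the model of~\cite{CK}, the birds start in the unit ball of $\mathbb{R}^3$, two birds are adjacent when they are within distance $r\leq 1$, and
$$v_i(t+1)=v_i(t)+a_i\sum_{j\in\mathcal{N}_i(t)}\bigl(v_j(t)-v_i(t)\bigr).$$
Here $\mathcal{N}_i(t)$ is the set of neighbors of $i$, and $\rho\leq a_i\leq 1/(|\mathcal{N}_i(t)|+1)$. The {\em flocks} are the connected components. The {\em hysteresis rule} allows a new edge $(i,j)$ to appear at time $t$ only if $\|v_i(t)-v_j(t)\|>\eps_o$, for a fixed $\eps_o\in(0,1]$. With or without this rule, the model is a {\sc rev} system with $q_i=1/a_i$, $m_{ij}=1$ for adjacent birds, and $m_{ii}\geq 1$. Thus $N\leq n/\rho$, and the system has gap $2\rho$.

\begin{theorem}\label{thm:vcs}
For any initial velocities, any number of flocks, and $0<\eps\leq 1$:
\begin{enumerate}
\item[\rm (a)] without hysteresis, $T_\eps=O\bigl(\eps^{-2}\log(n/\rho)\bigr)$;
\item[\rm (b)] with hysteresis, no edge is created after time $t_o=O\bigl(\log(n/\rho)/\rho\eps_o^2\bigr)$, and
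$T_\eps\leq t_o+O(n^2/\rho)\log(n/\rho\eps)$.
\end{enumerate}
\end{theorem}
\proof
(a) By Theorem~\ref{thm:rev}, it suffices to show that the gap is at least a constant. The reason is that a ball graph has many triangles (see~\cite{AAB} for related eigenvalue bounds). Let $V_i$ be the set of birds within distance $r$ of $i$, including $i$, and let $d_i=|V_i|$. A ball of radius $r$ is covered by $\kappa=5^3$ balls of radius $r/2$, so $V_i$ can be partitioned into at most $\kappa$ cliques. Hence $\sum_{j\in V_i}1/d_j\leq\kappa$, and $V_i$ contains a clique of size at least $d_i/\kappa$.

For $h\in\mathbb{R}^n$, put $e_i=\sum_{j\in V_i}(h_i+h_j)^2$. Since $2h_i=(h_i+h_j)+(h_i+h_k)-(h_j+h_k)$, we have
$4h_i^2\leq 3\bigl[(h_i+h_j)^2+(h_i+h_k)^2+(h_j+h_k)^2\bigr]$.
Averaging over all $j,k$ in the large clique gives
$$4d_ih_i^2\leq 6\kappa\,e_i+\frac{3\kappa^2}{d_i}\sum_{j\in V_i}e_j .$$
Summing over $i$ yields $4\sum_id_ih_i^2\leq 9\kappa^3\sum_ie_i$. Therefore
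$$\langle h,(I+P_t)h\rangle_q=\frac12\sum_ie_i+2\sum_i(q_i-d_i)h_i^2\geq\frac{2}{9\kappa^3}\,\|h\|_q^2 ,$$
so the gap is at least $2/(9\kappa^3)$.

(b) By~(\ref{sets}), $\|z_i(t)\|\leq 1+\sqrt{(t/\rho)\log(n/\rho)}$. Two birds within distance $r$ satisfy $t\|v_i-v_j\|\leq 1+\|z_i\|+\|z_j\|$. So their velocities differ by at most $\eps_o$ from time $t_o$ on, and edges can then only disappear.

Let $W_t$ be the sum over all birds of $q_i\|v_i-\hat v_i\|^2$, where $\hat v_i$ is the $q$-weighted mean velocity of the flock of $i$ at time $t$. We have $W_{t_o}\leq n^3/\rho$. We use the variance argument of~\cite{CK}. One averaging step preserves the mean of a flock and lowers its contribution by
$$\sum_{i,j}m_{ij}\|v_j(t)-v_i(t+1)\|^2\geq\frac12\sum_i\max_{j:\,m_{ij}>0}\|v_i-v_j\|^2\geq\frac{\Delta^2}{2n},$$
where $\Delta$ is the diameter of its velocities. The first inequality uses $m_{ii}\geq 1$; the second is Cauchy-Schwarz along a path. The contribution of the flock is at most $n\Delta^2/\rho$, and splitting a flock cannot increase it. Hence $W_{t+1}\leq(1-\rho/2n^2)W_t$ for $t\geq t_o$. Since $v_i^\infty$ lies in the convex hull of the velocities in the current flock of $i$, we have $\|v_i(t)-v_i^\infty\|\leq 2\sqrt{W_t}$, and the bound follows.
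\proofend

\subsection{The Vicsek and Motsch-Tadmor Models}\label{app:vic}

Suppose first that $\psi_{ij}\in\{0,1\}$ and that new edges obey the hysteresis rule. The left-hand side of~(\ref{soft}) is at most $\sum_j\psi_{ij}\|v_i-v_j\|/\eps_o$. By Cauchy-Schwarz, the system is $(1/\eps_o)$-soft.

Suppose instead that $\psi_{ij}=\psi(\|x_i-x_j\|)$, where $\psi$ takes values in $[0,1]$, $\psi(0)=1$, $\psi$ vanishes on $[1,\infty)$, and $\psi^{1/k}$ is $\ell$-Lipschitz for some real $k\geq 2$. From time $t-1$ to time $t$, the distance between $i$ and $j$ changes by at most $\|v_i(t)-v_j(t)\|$; hence
$$\bigl(\psi_{ij}(t)-\psi_{ij}(t-1)\bigr)_+\leq k\ell\,\psi_{ij}(t)^{1-1/k}\,\|v_i(t)-v_j(t)\| .$$
By H\"older's inequality, $\sum_j\psi_{ij}^{1-2/k}\leq n^{2/k}d_i$. By Cauchy-Schwarz, (\ref{soft}) then holds with $\Lambda=k\ell\,n^{1/k}$. For the cutoff $\psi(s)=e^{-s/(1-s)}$, differentiation shows that $\psi^{1/k}$ is $k$-Lipschitz for every $k\geq 2$. Taking $k=\max\{2,\log n\}$ gives $\Lambda=O(\log^2n)$. Theorem~\ref{thm:vic} now yields the following.

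\begin{theorem}\label{thm:apps}
Consider an {\sc mt} or {\sc vic} system that obeys the hysteresis rule or has a fixed cutoff $\psi$ with $\sqrt\psi$ Lipschitz. For any $\lambda\in(0,1]$, fixed $\eps_o$, and $0<\eps\leq 1$,
$$T_\eps=O\bigl(R/\eps+\eps^{-2}n^5\log^2n\bigr).$$
If the birds have inertia, the factor $n^5\log^2n$ can be replaced by $\log^2n$ under the hysteresis rule, and by $\log^6n$ for the cutoff $e^{-s/(1-s)}$.
\end{theorem}

\subsection{The Cucker-Smale Equations}\label{app:cs}

In continuous time, the model of Cucker and Smale~\cite{CS} reads
$$\dot x_i=v_i,\qquad\dot v_i=\frac1n\sum_j\psi(\|x_i-x_j\|)(v_j-v_i),\qquad\psi(s)=(1+s^2)^{-\beta}.$$
For $\beta\leq 1/2$, the birds always form a single flock~\cite{CS, HL}. For $\beta>1/2$, the outcome depends on the initial state; on the line it was classified in~\cite{HKPZ}. We give a rate that holds for all initial states in every dimension.

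\begin{theorem}\label{thm:cs}
Let $\beta>1/2$ and $\gamma=\min\{1/2,\,1-1/(2\beta)\}$. Every solution satisfies, for all $i$ and $t>0$,
$$\|v_i(t)-v_i^\infty\|\leq\frac{2R}{t}+\frac5\gamma\Bigl(\frac{\log n}{t}\Bigr)^{\gamma}.$$
For $\beta\leq 1$, the exponent of $t$ is optimal.
\end{theorem}
\proof
Put $\theta=\min\{2\beta,2\}$, so that $\psi(s)\leq s^{-\theta}$ and $\gamma=1-1/\theta$. Discretize $[0,t]$ with a step $h\leq 1/2$, updating first the velocities and then the positions. The pair $(x,hv)$ then obeys~(\ref{model}) with $p_{ij}=(h/n)\psi(\|x_i-x_j\|)$ for $i\neq j$. These matrices are symmetric and have gap 1. Locality fails, but neither~(\ref{zJ}) nor Lemma~\ref{lem:nash} uses it.

Split $\xi$ into the hops of length at most $r$ and the longer ones. The first part is antisymmetric and satisfies the hypothesis of Lemma~\ref{lem:nash} with $\ell^2=hr^{2-\theta}$. The second has expected norm at most $hr^{1-\theta}$ in each of the $t/h$ steps. With $r=(t/\log n)^{1/\theta}$, we obtain
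$$\|x_i(t)-t\,v_i(t)\|\leq R+\sqrt{2t\,r^{2-\theta}\log n}+t\,r^{1-\theta}\leq R+3t\Bigl(\frac{\log n}{t}\Bigr)^\gamma .$$
The scheme converges as $h\to 0$, so the bound holds for the differential equation. Since $\frac{d}{dt}(x_i/t)=-z_i/t^2$, the ratio $x_i/t$ is within $R/t+(3/\gamma)(\log n/t)^\gamma$ of a limit. The upper bound follows from $v_i=x_i/t-z_i/t$.

For two birds on the line, the distance $s$ satisfies $\ddot s=-\psi(s)\dot s$. This equation has a solution with $\dot s=\int_s^\infty\psi$. For that solution $s=\Theta(t^{1/(2\beta)})$ and $\dot s=\Theta(t^{1/(2\beta)-1})$, which is $\Theta(t^{-\gamma})$ when $\beta\leq 1$.
\proofend

\end{document}
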